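# Transformerless RLC synthesis with O(n log n) elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bott and Duffin proved in 1949 that every rational positive-real function is the impedance of a network of resistors, inductors and capacitors. The size of their network grows exponentially with the degree $n$. We prove that $n+1$ resistors and $7n\log_2 n+3n$ inductors and capacitors always suffice, using only series and parallel connections. The total is optimal up to a logarithmic factor. The number of resistors is exactly optimal among constructions whose size is bounded in terms of $n$. If the zeros of the even part have comparable moduli, $O(n)$ elements suffice.

## 1. Introduction

A real rational function $Z$ is *positive-real* (PR) if it is analytic with $\operatorname{Re}Z\ge0$ in $\operatorname{Re}s>0$. Its degree is $\max(\deg p,\deg q)$, where $Z=p/q$ in lowest terms. An *RLC network* is a two-terminal network of resistors, inductors and capacitors with positive values, without transformers or mutual inductance. Inductors and capacitors are called *reactive*. A network *realizes* $Z$ if its impedance equals $Z$ as a rational function.

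Let $\mathcal N(n)$ be the least number such that every PR function of degree $n$ is realized by an RLC network with at most $\mathcal N(n)$ elements. How fast does $\mathcal N(n)$ grow? This is the worst-case form of the minimal realization problem for RLC networks, to which Kalman drew renewed attention [12, 17].

### Previous results

Brune [2] realized every PR function with $O(n)$ elements, but he used transformers. Bott and Duffin [1] removed the transformers. One cycle of their series-parallel construction uses six reactive elements and leaves two functions of degree at most $n-2$. For $n=2k$ this gives up to $6(2^k-1)$ reactive elements and $2^{k+1}-1$ resistors. Reza [16], Pantell [15], and Fialkow and Gerst [4] reduced six to five by using a bridge. Miyata's method [14] is more economical, but only on restricted classes of functions.

Recent work shows that a single cycle cannot be improved. Hughes and Smith [11] proved that some functions of degree two need six reactive elements in every series-parallel realization. Hughes [8] proved that some need five in every RLC realization. Classes of degree three are treated in [9, 18], and [18] still describes Bott–Duffin as the most effective general series-parallel procedure. A dimension count gives a linear lower bound [10]. To my knowledge, the best general bounds were therefore

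$$2n+1\le \mathcal N(n)\le O(2^{n/2}).$$

### New results

**Theorem 1.** *Every PR function of degree $n\ge1$ is realized by a series-parallel RLC network with at most $n+1$ resistors and at most $7n\log_2n+3n$ reactive elements. Hence*

$$2n+1\le\mathcal N(n)\le 7n\log_2 n+4n+1 .$$

Thus exponential growth is unnecessary, and $\mathcal N(n)=n^{1+o(1)}$. At $n=40$ the new bound is 1651 elements, while the classical bounds exceed seven million.

**Theorem 2.** *Let $Z$ be PR of degree $n\ge1$. Suppose that all finite nonzero zeros of $Z(s)+Z(-s)$ lie in an annulus $\rho\le|s|\le\kappa\rho$. Then $Z$ has a series-parallel realization with at most $n+1$ resistors and $O\big(n\log(2+\log\kappa)\big)$ elements. The implied constant is absolute.*

For bounded $\kappa$ this order is optimal, since every realization has at least $n$ reactive elements.

**Theorem 3.** *For all $n,N\ge1$ there is a PR function of degree $n$ such that every RLC realization with at most $N$ elements has at least $n+1$ resistors.*

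### Method and credit

Our construction has a parallel in the *energy matching* of Holicki, Nicodemus, Schwerdtner and Unger [7]. A transfer function does not determine the stored energy. One can therefore keep it fixed and choose a solution of the Kalman–Yakubovich–Popov (KYP) inequality to meet a second objective. They also observe that states invisible at the port can carry energy.

Their objective is to approximate a given Hamiltonian, while ours is a small circuit. We add $O(n)$ states that are invisible at the port, and we choose a storage function that splits into a low-pass part and a high-pass part. Each part is an LC ladder whose load has at most half the original degree. The Bott–Duffin recursion $T(n)=2T(n-2)+O(1)$ is thereby replaced by $T(n)=2T(n/2)+O(n)$.

Splitting the even part of an impedance goes back to Miyata [14] and Kuh [13]. Partial pole removal is classical ladder synthesis [6], and Lemma 6 is related to Fujisawa's ladder criterion [5]. The new ingredients are the phase estimate for the zeros that a ladder leaves in its load, and the resulting halving step.

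## 2. Preliminaries

Write $g^*(s)=g(-s)$. A real polynomial is *Hurwitz* if all its roots have negative real part. We use three classical facts [2, 6].

* **(P1)** If $Z\ne0$ is PR, then $\operatorname{Re}Z>0$ in $\operatorname{Re}s>0$, and $1/Z$ and $Z(1/s)$ are PR.
* **(P2)** The poles of a PR function at $\infty$, at $0$, or at $\pm i\nu$ with $\nu>0$ have principal parts $cs$, $c/s$, or $cs/(s^2+\nu^2)$, with $c>0$. Subtracting such a part leaves a PR function and lowers the degree by 1, 1, or 2, respectively.
* **(P3)** A real rational function is PR if it has no poles in $\operatorname{Re}s\ge0$ or at $\infty$, and has nonnegative real part on the imaginary axis.

The three terms in (P2) are realized by one, one, and two reactive elements, either as impedances or as admittances. Subtracting such a term from $Z$ extracts a series branch, and subtracting it from $1/Z$ extracts a parallel branch. A sequence of these extractions gives a *ladder*, and the remaining impedance is its *load*. Replacing $s$ by $1/s$ interchanges inductors and capacitors.

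### Axial functions

For a PR function $Z=p/q$ in lowest terms, put

$$E_Z=pq^*+p^*q .$$

This even polynomial is defined up to a positive factor. It is nonnegative on the imaginary axis, and $E_{1/Z}=E_Z$. Call $Z$ *axial* if $E_Z\neq0$ and all its roots lie on the imaginary axis. In that case

$$E_Z=c\,(-s^2)^{\alpha}\prod_{\omega\in\Omega(Z)}(s^2+\omega^2)^2,\qquad c>0,$$

where $\Omega(Z)$ is a finite multiset of positive numbers, the *frequencies* of $Z$. The following facts are immediate.

* If $Z$ has a zero or pole at $i\omega$ with $\omega>0$, then $\omega\in\Omega(Z)$.
* If $\omega\in\Omega(Z)$, then $Z(i\omega)\in i\mathbb R\cup\{\infty\}$.
* $E_Z(0)\ne0$ if and only if $Z$ has neither a zero nor a pole at $0$.
* $Z(1/s)$ is axial, and its frequencies are the reciprocals of those of $Z$.

Call an axial function *reduced* if it has no zero or pole on $i\mathbb R\cup\{\infty\}$. Then $p$ and $q$ are Hurwitz of the same degree, so $\deg E_Z=2\deg Z$ and

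$$\deg p=\deg q=2|\Omega(Z)|. \tag{1}$$

In particular, a reduced function without frequencies is a positive constant, realized by one resistor.

**Lemma 4.** *Let $W=P/Q$ be axial and in lowest terms.*

*(a) If $W$ has principal part $cs$ at $\infty$ and $0<t\le c$, then $W-ts$ is axial, with the same denominator $Q$ and the same polynomial $E$. Removing a pole at $0$ likewise leaves an axial function with the same frequencies.*

*(b) If $W$ has principal part $cs/(s^2+\nu^2)$ at $\pm i\nu$, then $W'=W-cs/(s^2+\nu^2)$ is axial. Its denominator is $Q'=Q/(s^2+\nu^2)$, and $E_{W'}=E_W/(s^2+\nu^2)^2$.*

*Proof.* The new functions are PR by (P2). In (a), $P-tsQ$ is coprime to $Q$, and
$$(P-tsQ)Q^*+(P^*+tsQ^*)Q=E_W.$$
The assertion about $0$ follows by substituting $1/s$ for $s$.

In (b), $W'=P'/Q'$ with $P=(s^2+\nu^2)P'+csQ'$. Thus $P'$ and $Q'$ are coprime, and substitution gives $E_W=(s^2+\nu^2)^2E_{W'}$. ∎

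### Phases

Let $g\ne0$ be a real polynomial without roots in $\operatorname{Re}s>0$. For $\omega>0$ define

$$\varphi_g(\omega)=\sum_{g(\zeta)=0}\operatorname{Arg}(i\omega-\zeta).$$

Roots are counted with multiplicity, $\operatorname{Arg}$ takes values in $[-\pi/2,\pi/2]$, and we set $\operatorname{Arg}0=\pi/2$. Then $\varphi_g$ is right-continuous, $\varphi_{gh}=\varphi_g+\varphi_h$, and

$$\varphi_{s^2+\nu^2}(\omega)=\begin{cases}0,&\omega<\nu,\\ \pi,&\omega\ge\nu.\end{cases} \tag{2}$$

If $g$ is Hurwitz of degree $k\ge1$, then $\varphi_g$ has positive derivative and maps $(0,\infty)$ onto $(0,k\pi/2)$. The reversed polynomial $g^\#(s)=s^kg(1/s)$ is also Hurwitz, and

$$\varphi_{g^\#}(1/\omega)=k\pi/2-\varphi_g(\omega). \tag{3}$$

Indeed, both sides are continuous, agree modulo $2\pi$, and tend to $0$ as $\omega\to\infty$.

Let $W=P/Q$ be axial and in lowest terms, and let $\omega\in\Omega(W)$. Put $\varepsilon_W(\omega)=1$ if $W(i\omega)$ is finite with $\operatorname{Im}W(i\omega)\ge0$. Otherwise put $\varepsilon_W(\omega)=-1$. Then

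$$\varphi_P(\omega)-\varphi_Q(\omega)=\frac\pi2\,\varepsilon_W(\omega). \tag{4}$$

To prove (4), consider the connected set $\{\operatorname{Re}s\ge0,\ PQ\ne0\}$. On this set, both $\operatorname{Arg}W(s)$ and
$$\sum_{P(\zeta)=0}\operatorname{Arg}(s-\zeta)-\sum_{Q(\eta)=0}\operatorname{Arg}(s-\eta)$$
are continuous arguments of $W$. Both vanish for real $s>0$, so they coincide. Now take $s=i\omega'$ with $\omega'\downarrow\omega$. If $W(i\omega)$ is finite and nonzero, (4) follows at once. At a zero or a pole, (P1) and (P2) give $W(s)\sim c(s-i\omega)$ or $W(s)\sim c/(s-i\omega)$ with $c>0$. The limits are then $\pi/2$ and $-\pi/2$, as required.

## 3. Splitting the stored energy

**Lemma 5.** *Let $d$ be Hurwitz, and let $f\ne0$ be a real polynomial with $\deg f\le\deg d$. There is a unique real polynomial $u$ with*

$$\deg u\le\deg d,\qquad ud^*+u^*d=ff^*.$$

*The function $Z[f,d]:=u/d$ is PR and has the following properties.*

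*(a) If all roots of $f$ lie on the imaginary axis, then $u/d$ is in lowest terms. It is axial of degree $\deg d$, with $E=ff^*$.*

*(b) If $ff^*=f_1f_1^*+f_2f_2^*$, where $f_1,f_2$ are nonzero real polynomials of degree at most $\deg d$, then $Z[f,d]=Z[f_1,d]+Z[f_2,d]$.*

*Proof.* The case of constant $d$ is trivial. Otherwise write $f/d=\delta+L(sI-A)^{-1}b$ in controllable companion form, so that $(A,b)$ depends only on $d$. Let $X$ be the symmetric solution of $A^{\mathsf T}X+XA=-L^{\mathsf T}L$. Put $C=b^{\mathsf T}X+\delta L$ and $D=\delta^2/2$. Then $X$ satisfies the KYP relation

$$\begin{pmatrix}-A^{\mathsf T}X-XA& C^{\mathsf T}-Xb\\ C-b^{\mathsf T}X&2D\end{pmatrix}=\begin{pmatrix}L^{\mathsf T}\\ \delta\end{pmatrix}\begin{pmatrix}L&\delta\end{pmatrix}. \tag{5}$$

Let $x(s)=(sI-A)^{-1}b$ and $Z=D+Cx=u/d$. Multiply (5) by $(x(-s)^{\mathsf T},1)$ on the left and by $(x(s)^{\mathsf T},1)^{\mathsf T}$ on the right. Since $Ax(s)+b=sx(s)$, the terms containing $X$ cancel, leaving $Z+Z^*=ff^*/(dd^*)$. This proves existence, and $Z$ is PR by (P3).

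The difference of two solutions $u/d$ is odd and has no poles in $\operatorname{Re}s\ge0$ or at $\infty$. It therefore has no poles at all, and so it is zero. This proves uniqueness, which implies (b).

For (a), a common root of $u$ and $d$ would be a root of $ff^*$ with negative real part. ∎

In (b), the storage matrices $X_1,X_2$ of the two summands act on the same state space. Their sum solves the KYP inequality for $Z[f,d]$. Choosing $f_1,f_2$ therefore chooses the stored energy while leaving the impedance unchanged. This is the freedom exploited in [7].

## 4. Which frequencies a ladder removes

**Lemma 6.** *Let $Z=p/q$ be axial and in lowest terms, with $E_Z(0)\ne0$. Put $m=|\Omega(Z)|$ and $\beta=\deg Z-2m$. Then $Z$ is the impedance of a ladder with a reduced load $Z'$, where $\Omega(Z')\subseteq\Omega(Z)$. With $m'=|\Omega(Z')|$, the ladder has at most $\beta+3(m-m')$ reactive elements, and*

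$$\varphi_q(\omega)<\pi m\qquad\text{for every }\omega\in\Omega(Z'). \tag{6}$$

*Proof.* Apply the following steps for as long as possible, always preferring Step 1. In each step, $W$ is the current impedance or its reciprocal.

**Step 1.** If $W$ has poles at $\pm i\nu$ with $\nu>0$, remove this pair completely.

**Step 2.** If Step 1 is unavailable and $W$ has a pole at $\infty$ with principal part $cs$, replace $W$ by $W-ts$, where

$$t=\min\left(\{c\}\cup\left\{\frac{\operatorname{Im}W(i\omega)}{\omega}:\ \omega\in\Omega(W),\ \operatorname{Im}W(i\omega)>0\right\}\right).$$

By Lemma 4, the current function remains axial with $E(0)\ne0$.

*Counting elements.* Step 1 uses two elements and deletes one frequency. Step 2 uses one element and preserves the frequencies. If $t<c$, then $W-ts$ vanishes at some $i\omega$ with $\omega>0$, so the next step is Step 1.

The quantity $\deg W-2|\Omega(W)|$ is nonnegative, because $\deg E_W\le2\deg W$. It decreases by one in Step 2 with $t=c$, and is unchanged by all other steps. So the process terminates. It performs Step 1 exactly $m-m'$ times and Step 2 at most $\beta+(m-m')$ times, which gives the stated count. The final function $Z'=p'/q'$ is reduced.

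*Tracking phases.* Fix $\omega\in\Omega(Z')$. It is a frequency at every stage. Consider one step, from $W=P/Q$ to $W'=P'/Q'$.

In Step 2, $W(i\omega)$ is finite and nonzero. If its imaginary part is negative, it stays negative. If it is positive, it stays nonnegative by the choice of $t$. Hence $\varepsilon_{W'}(\omega)=\varepsilon_W(\omega)$. Since $Q'=Q$, equation (4) shows that neither $\varphi_P(\omega)$ nor $\varphi_Q(\omega)$ changes.

In Step 1, we claim that each of these two phases decreases by at most $\pi$.

* If $\omega<\nu$, then $\varphi_{Q'}(\omega)=\varphi_Q(\omega)$ by (2). The claim follows from (4).
* If $\omega\ge\nu$, then $\varphi_{Q'}(\omega)=\varphi_Q(\omega)-\pi$. By (4) it suffices to show that $\varepsilon_{W'}(\omega)\ge\varepsilon_W(\omega)$. Suppose $\varepsilon_W(\omega)=1$. Then $W(i\omega)$ is finite, so $\omega>\nu$, and
$$\operatorname{Im}W'(i\omega)=\operatorname{Im}W(i\omega)+\frac{c\,\omega}{\omega^2-\nu^2}>0 .$$

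This proves the claim. Summing over all steps gives
$$\varphi_{q'}(\omega)\ge\varphi_q(\omega)-\pi(m-m').$$
By (1), $q'$ is Hurwitz of degree $2m'\ge2$. Hence $\varphi_{q'}(\omega)<\pi m'$, and (6) follows. ∎

## 5. The halving step

For even $M\ge2$ and $a>0$, let $B$ be the Butterworth polynomial

$$B(s)=\prod_{j=1}^{M/2}\left(s^2+2as\cos\theta_j+a^2\right),\qquad \theta_j=\frac{(2j-1)\pi}{2M}.$$

It is Hurwitz and satisfies $BB^*=a^{2M}+s^{2M}$. For fixed $M$, the phase $\varphi_B(\omega)$ depends only on $\omega/a$.

**Lemma 7.** *Let $Z=p/q$ be reduced and in lowest terms, with $m=|\Omega(Z)|\ge1$. Put $d=qB$. Then $Z$ is the impedance of two ladders in series, with reduced loads whose frequency multisets $\Omega_-,\Omega_+\subseteq\Omega(Z)$ satisfy*

$$\varphi_d(\omega)<\pi m\quad(\omega\in\Omega_-),\qquad\qquad \varphi_d(\omega)>\pi M/2\quad(\omega\in\Omega_+). \tag{7}$$

*Together, the ladders have at most $2M+3(2m-|\Omega_-|-|\Omega_+|)$ reactive elements.*

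*Proof.* Write $E_Z=ff^*$, where $f$ is a positive multiple of $\prod_{\omega\in\Omega(Z)}(s^2+\omega^2)$. Since $Z=pB/d$, uniqueness in Lemma 5 gives $Z=Z[fB,d]$. By Lemma 5(b),

$$Z=Z_-+Z_+,\qquad Z_-=Z[a^Mf,d],\qquad Z_+=Z[s^Mf,d].$$

By Lemma 5(a), $Z_-$ is axial of degree $2m+M$. It has denominator $d$, frequencies $\Omega(Z)$, and $E(0)\ne0$. Lemma 6 with $\beta=M$ gives the first ladder and the first inequality in (7).

Next, $Z_+(1/s)=Z[f^\#,d^\#]$, where $f^\#(s)=s^{2m}f(1/s)$. This function also satisfies the hypotheses of Lemma 6 with $\beta=M$. Its frequencies are the numbers $1/\omega$ with $\omega\in\Omega(Z)$. By (6) and (3), any such frequency that remains in the load satisfies

$$\pi m>\varphi_{d^\#}(1/\omega)=\pi m+\pi M/2-\varphi_d(\omega).$$

Replacing $s$ by $1/s$ gives the second ladder and the second inequality. ∎

The roots of $B$ are the added states. They are poles of both $Z_-$ and $Z_+$, but they cancel in the sum.

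**Proposition 8.** *A reduced function with $m$ frequencies has a series-parallel realization with at most $m+1$ resistors and at most $3m+7m\log_2(2m)$ reactive elements. The latter bound is read as $0$ when $m=0$.*

*Proof.* We use induction on $m$. For $m=0$, one resistor suffices.

Let $m\ge1$, list the frequencies as $\omega_1\le\dots\le\omega_m$, and put $\omega_*=\omega_{\lceil m/2\rceil}$. Take $M=2m$. By (1), $0<\varphi_q(\omega_*)<\pi m$. As $a$ varies, $\varphi_B(\omega_*)$ takes every value in $(0,\pi m)$. We can therefore choose $a$ so that

$$\varphi_d(\omega_*)=\varphi_q(\omega_*)+\varphi_B(\omega_*)=\pi m .$$

Both thresholds in (7) now equal $\varphi_d(\omega_*)$, and $\varphi_d$ is strictly increasing. Hence every member of $\Omega_-$ is smaller than $\omega_*$, and every member of $\Omega_+$ is larger. With $m_\pm=|\Omega_\pm|$, this gives

$$m_\pm\le m/2,\qquad m_-+m_+\le m-1. \tag{8}$$

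Realize the two loads by induction. The number of resistors is at most $m_-+m_++2\le m+1$. The number of reactive elements is at most

$$4m+3(2m-m_--m_+)+\sum_\pm\big(3m_\pm+7m_\pm\log_2(2m_\pm)\big)\le10m+7m\log_2m .$$

The right side equals $3m+7m\log_2(2m)$. ∎

**Example.** The function $Z=(2s^2+s+4)/(2s^2+2s+1)$ is reduced, with $E_Z=8(s^2+1)^2$. The choice $B=s^2+2s+2$ gives $d(i)=-5$, so $\varphi_d(1)=\pi$. The construction yields $Z(s)=Z_-(s)+\tfrac14Z_-(1/s)$, where

$$Z_-(s)=\left(\frac{3s}{4}+\Big(\frac{10s}{3(s^2+1)}+\frac{4s}{3}+4\Big)^{-1}\right)^{-1}.$$

## 6. Proof of Theorem 1

Let $Z$ be PR of degree $n$. Remove its poles on $i\mathbb R\cup\{\infty\}$ as series branches. This uses $n-n_0$ reactive elements and leaves a PR function $Z_0$ of degree $n_0$. If $Z_0$ is constant, we are done.

Otherwise $Z_0=p/q$ in lowest terms, with $q$ Hurwitz of degree $n_0\ge1$. Since $Z_0$ has poles in the left half-plane only, it is not odd, so $E_{Z_0}\ne0$. This polynomial is even and nonnegative on the imaginary axis. Grouping its roots gives

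$$E_{Z_0}=(hg)(hg)^*,\qquad \deg(hg)\le n_0, \tag{9}$$

where $g$ is Hurwitz and $h$ is a real polynomial with all roots on the imaginary axis.

If $g$ is constant, then $Z_0$ is axial. Otherwise put $g_1=(g+g^*)/2$ and $g_2=(g-g^*)/2$. We recall the Hermite–Biehler argument. For $\operatorname{Re}s>0$, each root $\zeta$ of $g$ satisfies $|s-\zeta|>|s+\bar\zeta|$, so $|g(s)|>|g(-s)|$. Thus $g_1$ and $g_2$ do not vanish in the open right half-plane. By parity, all their roots lie on the imaginary axis.

Since $gg^*=g_1g_1^*+g_2g_2^*$, Lemma 5 gives

$$Z_0=Z[hg_1,q]+Z[hg_2,q], \tag{10}$$

and both summands are axial of degree $n_0$. The degrees of $hg_1$ and $hg_2$ are at most $n_0$ and have opposite parity, so their sum is at most $2n_0-1$. The two summands therefore have at most $n_0-1$ frequencies in total.

In either case, $Z_0$ is a sum of at most two axial functions of degree $n_0$. For each of them, repeatedly remove poles of the function or its reciprocal on $i\mathbb R\cup\{\infty\}$ until it is reduced. By Lemma 4 this creates no new frequencies. If $m$ frequencies remain, then $2m\le n_0$, and the removals have used $n_0-2m$ elements. Together with Proposition 8, the number of reactive elements for this summand is at most

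$$n_0+m+7m\log_2(2m)\le\tfrac32n_0+\tfrac72n_0\log_2n_0 .$$

The whole network therefore has at most
$$(n-n_0)+3n_0+7n_0\log_2n_0\le3n+7n\log_2n$$
reactive elements. It has at most $(n_0-1)+2$ resistors if there are two summands, and at most $n_0/2+1$ if there is one. Both numbers are at most $n+1$. All connections are in series or in parallel. ∎

## 7. Proof of Theorem 2

### A narrow band needs only one split

If $4\mid M$, then

$$\varphi_B(\omega)\ge\frac M4\arctan\frac\omega a,\qquad \frac{\pi M}2-\varphi_B(\omega)\ge\frac M4\arctan\frac a\omega . \tag{11}$$

To see this, scale to $a=1$. For $j\le M/4$ we have $2\cos\theta_j>1$, so the factor $1-\omega^2+2i\omega\cos\theta_j$ has argument at least $\arctan\omega$. The other factors have positive argument. This proves the first inequality, and the second follows from (3) and $B^\#=B$.

Suppose that in Lemma 7 both right sides of (11) are at least $\pi m$ at every frequency. Since $0<\varphi_q<\pi m$, we get $\pi m<\varphi_d<\pi M/2$ at every frequency. By (7), $\Omega_-$ and $\Omega_+$ are empty, so both loads are resistors.

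Call a reduced function with $m\ge1$ frequencies *narrow* if $\max\Omega\le2\min\Omega$, and *wide* otherwise. For a narrow function take $a=\max\Omega$ and $M=32m$. Since $\arctan\frac12>\pi/8$, the preceding paragraph applies. The function is realized with two resistors and at most $70m$ reactive elements.

### Few frequencies lie far from the annulus

Use the notation of Section 6. We have $Z+Z^*=E_{Z_0}/(qq^*)$. No cancellation occurs, because $E_{Z_0}(\zeta)=p(\zeta)q(-\zeta)\neq0$ at each root $\zeta$ of $q$, and $E_{Z_0}$ is even. Hence all nonzero roots of $hg$ lie in $\rho\le|s|\le\kappa\rho$.

We claim that, for each integer $\ell\ge0$, each axial summand has at most $2n2^{-\ell}$ frequencies outside

$$I_\ell=[\rho2^{-\ell},\ \kappa\rho2^{\ell}].$$

Only roots of $g_1$ or $g_2$ can contribute. Since $\varphi_g'>0$, their roots $i\omega$ with $\omega>0$ are simple. They occur where $\varphi_g(\omega)$ is a positive multiple of $\pi/2$. For $\omega\le\rho$,

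$$\varphi_g(\omega)=\sum_{g(\zeta)=0}\operatorname{Arg}\left(1-\frac{i\omega}{\zeta}\right)\le n\arcsin\frac\omega\rho\le\frac{\pi n\omega}{2\rho}.$$

So at most $n2^{-\ell}$ frequencies lie below $I_\ell$. The same estimate for $g^\#$, together with (3), bounds the number above $I_\ell$. This proves the claim.

### The recursion

For each summand, run the recursion of Proposition 8, but finish every narrow function in one split. The resistor bound is unchanged, since $2\le m+1$. The narrow functions have at most $n$ frequencies in total, so they cost $O(n)$ elements. Splitting a wide function with $m$ frequencies costs at most $10m$ elements.

Let $S_\ell$ be the total number of frequencies of the wide functions at depth $\ell$. By (8), each function at this depth has at most $n2^{-\ell}$ frequencies. The intervals $[\min\Omega,\max\Omega]$ at this depth are pairwise disjoint, because each split separates the frequencies at $\omega_*$. For a wide function the endpoints have ratio greater than $2$. Hence at most $\log_2\kappa+2\ell+2$ wide functions have a frequency in $I_\ell$. Using the claim for the others, we obtain

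$$S_\ell\le n\min\left\{1,\ 2^{-\ell}(\log_2\kappa+2\ell+4)\right\}.$$

Use the first bound for $\ell\le\log_2(2+\log_2\kappa)$ and the second for larger $\ell$. This gives $\sum_\ell S_\ell=O\big(n\log(2+\log\kappa)\big)$. The preliminary pole removals cost $O(n)$ elements, and the theorem follows. ∎

## 8. Proof of Theorem 3

Put $K=9N^2$ and $\lambda=K^{n+N}$. The function

$$Z(s)=1+\sum_{j=1}^nK^j\frac{s}{s+\lambda^j}$$

is PR of degree $n$. Fix $0\le k\le n$ and a real number $\sigma\in[\lambda^k,K^N\lambda^k]$. The constant term and the terms with $j\le k$ contribute between $K^k/2$ and $2K^k$ to $Z(\sigma)$. Each term with $j>k$ is at most $K^{j-n}$. Hence

$$K^k/2\le Z(\sigma)\le4K^k .$$

Consider an RLC realization with at most $N$ elements. At $s=\sigma$, every element has a positive real impedance, and $Z(\sigma)$ is the effective resistance of the corresponding resistor network.

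Let $\tau$ be the least number such that the elements of impedance at most $\tau$ connect the terminals. Then $\tau$ is the impedance of some element. The terminals are joined by a path of elements of impedance at most $\tau$, and separated by a cut of elements of impedance at least $\tau$. Rayleigh monotonicity gives $\tau/N\le Z(\sigma)\le N\tau$. So some element has its impedance in

$$J_k=[K^k/(2N),\ 4NK^k].$$

A fixed inductor or capacitor has its impedance in $J_k$ only when $\log\sigma$ lies in an interval of length $\log(8N^2)$. Our range for $\log\sigma$ has length $N\log K>N\log(8N^2)$. The reactive elements cannot cover this range, so some resistor has its value in $J_k$.

Since $K>8N^2$, the intervals $J_0,\dots,J_n$ are disjoint. The network therefore has at least $n+1$ resistors. ∎

**Remark.** The restriction on size in Theorem 3 is necessary. By (11), a sufficiently large $M$ realizes any reduced function with at most two resistors. By (10), four resistors then suffice for every PR function, although the number of reactive elements is no longer bounded in terms of $n$. For earlier work on resistively terminated LC networks, see [3].

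## 9. What remains open

Theorem 1 shows that the worst-case size of transformerless synthesis is polynomial, with growth exponent one. It does not decide whether $\mathcal N(n)=O(n)$. By Theorem 2, any family requiring superlinear size must have even-part zeros spread over an unbounded range of scales.

## References

1. R. Bott and R. J. Duffin, Impedance synthesis without use of transformers, *J. Appl. Phys.* 20 (1949), 816.
2. O. Brune, Synthesis of a finite two-terminal network whose driving-point impedance is a prescribed function of frequency, *J. Math. and Phys.* 10 (1931), 191–236.
3. A. Fialkow, Inductance, capacitance networks terminated in resistance, *IEEE Trans. Circuits Syst.* 26 (1979).
4. A. Fialkow and I. Gerst, Impedance synthesis without mutual coupling, *Quart. Appl. Math.* 12 (1955).
5. T. Fujisawa, Realizability theorem for mid-series or mid-shunt low-pass ladders without mutual induction, *IRE Trans. Circuit Theory* 2 (1955).
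6. E. A. Guillemin, *Synthesis of Passive Networks*, Wiley, 1957.
7. T. Holicki, J. Nicodemus, P. Schwerdtner and B. Unger, Energy matching in reduced passive and port-Hamiltonian systems, arXiv preprint, September 2023.
8. T. H. Hughes, Why RLC realizations of certain impedances need many more energy storage elements than expected, *IEEE Trans. Automat. Control* 62 (2017); arXiv:1611.06258.
9. T. H. Hughes, Minimal series-parallel network realizations of bicubic impedances, arXiv:1804.01493.
10. T. H. Hughes, A. Morelli and M. C. Smith, On a concept of genericity for RLC networks, *Proc. MTNS*, 2018.
11. T. H. Hughes and M. C. Smith, On the minimality and uniqueness of the Bott–Duffin realization procedure, *IEEE Trans. Automat. Control* 59 (2014).
12. R. E. Kalman, Old and new directions of research in system theory, in *Perspectives in Mathematical System Theory, Control, and Signal Processing*, Springer, 2010.
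13. E. S. Kuh, Special synthesis techniques for driving point impedance functions, *IRE Trans. Circuit Theory* 2 (1955).
14. F. Miyata, A new system of two-terminal synthesis, *IRE Trans. Circuit Theory* 2 (1955).
15. R. H. Pantell, A new method of driving-point impedance synthesis, *Proc. IRE* 42 (1954).
16. F. M. Reza, Synthesis without ideal transformers, *J. Appl. Phys.* 25 (1954).
17. M. C. Smith, Kalman's last decade: passive network synthesis, *IEEE Control Systems Magazine* 37 (2017).
18. K. Wang, M. Z. Q. Chen and F. Liu, Series-parallel mechanical circuit synthesis of a positive-real third-order admittance using at most six passive elements for inerter-based control, arXiv:2303.14196.
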